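# Breakdown of the invariant torus in the Hopf-zero singularity: chaos without equilibria

Claude

*Autonomous unpublished manuscript*

## Summary

The known route to chaos in unfoldings of the Hopf-zero singularity is the splitting of a heteroclinic sphere. It concerns one of Takens' six types, and parameters in an exponentially thin wedge. We determine which analytic unfoldings of the other five types are chaotic. Apart from three boundary values of a normal form coefficient $a$, chaos occurs exactly when the singularity has an elliptic sector, $2/3<a<3/2$, and two first integrals of the singularity are independent. The last condition is open and dense.

In that case there are horseshoes, with no equilibrium nearby, in parameter regions of polynomial size, and there are Hénon-like attractors. The invariant torus of the classical bifurcation diagram breaks down when its radius is of order $1/|\log\mu|$, and this threshold is sharp.

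*Keywords:* Hopf-zero bifurcation, torus breakdown, exponentially small splitting, scattering map, strange attractors.

## 1. Introduction

A Hopf-zero singularity is a germ $X^*$ of a vector field on $\mathbb R^3$ which vanishes at the origin and has eigenvalues $0,\pm i\omega$ there, with $\omega\ne0$. All vector fields and families in this paper are real analytic.

Assume the usual generic conditions on the 2-jet of $X^*$ and on the dependence on two parameters; we then call the unfolding *transversal*. For any given $n$, after changing variables and parameters and multiplying by a positive function, it takes the form $X_{\mu,\nu}=N+R$. Here $R=O(|(w,z,\mu,\nu)|^n)$, and $N$ is given, for $(w,z)\in\mathbb C\times\mathbb R$ and $x=|w|^2$, by

$$
\dot w=w\big(az+i\Omega(x,z)\big),\qquad \dot z=\mu+\nu z+z^2+bx+\ell z^3+g(x,z). \tag{1}
$$

We have $a\neq0$, $b=\pm1$ and $g=O(|(w,z)|^4)$. The coefficients depend analytically on the parameters, and $\Omega(0,0)=1$ when $\mu=\nu=0$. We always assume the standard cubic condition $\ell\ne0$.

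Takens' six types [Tak74] fall into three groups [Guc81, GH90, Kuz04].

- *Heteroclinic type*: $a<0$, $b=1$. Along a curve of parameters, $N$ has two saddle-foci joined by a segment and by a sphere.
- *Elliptic type*: $a>0$, $b=-1$. For $\mu>0$, $N$ has an invariant torus, born from a periodic orbit, which grows with $|\nu|$ until it leaves the neighborhood under study.
- *Saddle type*: $ab>0$. There is no torus.

The central question is which unfoldings contain chaotic dynamics. Work on it has concentrated on the heteroclinic type, which [BCS18a] singles out as the candidate.

For that type, Broer and Vegter [BV84] obtained Shilnikov orbits by flat perturbations. Baldomá, Castejón and Seara [BCS13, BCS18a, BCS18b] computed the exponentially small splitting of both connections in analytic families. Building on this and on [DIKS13], Baldomá, Ibáñez and Seara [BIS20] proved the existence of Shilnikov orbits when $-2<a<0$ and certain Stokes constants do not vanish. Their parameters lie in a wedge of exponentially small width.

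We answer the question for the remaining types. We know of no earlier proof of chaos for any of them.

### 1.1 Main results

Call an unfolding *chaotic* if, for every neighborhood $V$ of the origin, there are arbitrarily small $(\mu,\nu)$ for which $X_{\mu,\nu}$ has a compact invariant set in $V$ with positive topological entropy.

For the elliptic type put

$$
p=2\max(a,1/a)-2,\qquad \gamma=\max(1,\,2/a-1).
$$

Thus $2/3<a<3/2$ means $p<1$, and then $1\le\gamma<2$.

Suppose $0<p<1$. We shall see that every point $(w,0)$ with $w\neq0$ small is homoclinic to the origin under $X^*$. Along its orbit the limits

$$
H^\pm=\lim_{t\to\pm\infty}x^{-1/a}\Big(z^2+\frac{x}{a-1}\Big)
$$

exist, and they are first integrals. We call $X^*$ *integrable* if $dH^+\wedge dH^-\equiv0$. In that case the homoclinic region is foliated by invariant pinched tori.

**Theorem 1.1.** *Let $X^*$ be a Hopf-zero singularity which is not of heteroclinic type, with $\ell\neq0$ and $a\notin\{2/3,1,3/2\}$. A transversal unfolding of $X^*$ is chaotic if and only if*

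$$
b=-1,\qquad \tfrac23<a<\tfrac32,\qquad X^*\text{ is not integrable.}
$$

*Among the singularities satisfying the first two conditions, the third is open and dense for the supremum norm on any fixed complex ball.*

Reversing time changes the sign of $\ell$, so we state the second result for $\ell<0$. For $\ell>0$ the attractors become repellers.

**Theorem 1.2.** *Let $X_{\mu,\nu}$ be one of the chaotic unfoldings of Theorem 1.1, with $\ell<0$.*

1. *For every neighborhood $V$ of the origin there is $c>0$ with the following property. For every small $\mu>0$, there is an interval of values $\nu\in(0,\mu^{\gamma/2})$, of length at least $c\mu^{\gamma/2}$, for which $X_{\mu,\nu}$ has a horseshoe in $V$.*

2. *For every $V$ there are segments of parameters, arbitrarily close to $(0,0)$, along which a quadratic homoclinic tangency of a dissipative periodic orbit in $V$ unfolds generically. They contain sets of positive length with Hénon-like strange attractors, and parameters with infinitely many attracting periodic orbits.*

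3. *There are constants $A>0$ and $J>0$, depending only on $X^*$, such that the following holds with*

$$
\rho_*(\mu)=\frac{2A}{(1-p)\,|\log\mu|},\qquad \nu_*(\mu)=J|\ell|\,\mu^{\gamma/2}\rho_*(\mu)^{2-\gamma}.
$$

   *For each $\eta\in(0,1/2)$ there is a neighborhood $V$ such that, for small parameters:*

   *(a) If $\mu\le0$ or $\nu\le(1-\eta)\nu_*(\mu)$, every compact invariant set in $V$ has zero entropy. If in addition $\mu>0$ and $\nu/\mu$ is large, there is an attracting invariant torus. Its outer radius is asymptotic to $\rho_*\,(\nu/\nu_*)^{1/(2-\gamma)}$ as $\mu\to0$ and $\nu/\mu\to\infty$.*

   *(b) The proportion of $\nu\in[(1+\eta)\nu_*,\eta^{-1}\nu_*]$ for which there is a horseshoe in $V$ tends to one as $\mu\to0^+$.*

**Remark 1.3.** The chaotic parameters above satisfy $|\nu|\le\sqrt\mu$, so there is no equilibrium near the origin. By item 1 they have area at least $cr^3$ in the disc of radius $r$. For $1<a<3/2$, the breakdown curve is $\nu\sim\mathrm{const}\cdot\sqrt\mu/|\log\mu|$.

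**Remark 1.4.** No Stokes constant is assumed to be nonzero. On the other hand, we do not compute $A$, we do not estimate the measure of the parameters with strange attractors, and we do not treat $a\in\{2/3,1,3/2\}$.

### 1.2 The mechanism and its antecedents

For the elliptic type, the variable $u=|w|^{-1/a}$ turns the quadratic part of (1), with $\nu=0$, into

$$
\ddot u=-\mu u+u^{1-2a}.
$$

This is a particle scattered by a repulsive potential and sent back by a weak harmonic force. The remainder $R$ acts as a periodic forcing. At each scattering it changes the energy by an exponentially small amount, which depends on $\arg w$.

The harmonic force is isochronous, so the return time depends on the energy only through the tail of the potential. This dependence stays bounded as $\mu\to0$ if $p>1$, and diverges if $p<1$. The value $a=3/2$ is the Coulomb potential. When the dependence diverges, any nonconstant kick eventually produces chaos. These orbits are much larger than $\sqrt\mu$, so the usual scaling of the variables does not see them.

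Several ideas come from elsewhere. Composing a scattering map of the singularity with a long transit is the scheme of parabolic implosion [Dou94]. The wave operators are those of classical scattering theory [Sim71]. The return map resembles Zaslavsky's map [Zas78]. We study it with the annulus principle [AS77], and we produce tangencies much as Duarte [Dua94] does for the standard map. As in [BCS18a], exponential smallness comes from periodicity and analytic continuation. Our lower bound uses a theorem of Ahlfors and Heins [AH49] instead of an inner equation.

Section 2 states the intermediate results and deduces the theorems from them. Section 3 treats the exponentially small scattering, Section 4 the return map, Section 5 the location of invariant sets, and Section 6 the tangencies.

## 2. Scheme of the proof

### 2.1 Preliminary considerations

To obtain (1), start from the Poincaré–Dulac normal form in the variables and parameters, which commutes with rotations of $w$. Take a multiple of $\dot x/x$ as the new $z$. Multiplying the field by $1+kz$ and redefining $z$ in the same way adds $3bk$ to the coefficient of $xz$ in $\dot z$. By the implicit function theorem, this coefficient can be removed for all small parameters. Scalings finish the reduction. A normalization of $X^*$ extends to any unfolding, and transversality means that the coefficients $\mu,\nu$ are coordinates in parameter space.

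The change $(t,w,z)\mapsto(-t,\bar w,-z)$ reverses the signs of $\nu$ and $\ell$. We assume $\ell<0$.

We fix $n$ large in terms of the 3-jet of $X^*$. The letters $K,c$ denote positive constants, and $C$ denotes constants which are also independent of $n$. We write $f\asymp f'$ if $c\le f/f'\le K$. The dependence of $a$ on the parameters changes the powers below only by factors $1+o(1)$.

The field $N$ projects to the planar system

$$
\dot x=2axz,\qquad \dot z=\mu+\nu z+z^2+bx+\ell z^3+g. \tag{2}
$$

Its *energy* is

$$
E=x^{-1/a}\Big(\mu+z^2+\frac{bx}{1-a}\Big),\qquad \dot E=2x^{-1/a}z\,(\nu z+\ell z^3+g). \tag{3}
$$

Its divergence with respect to the area form $x^{-1-1/a}dx\,dz$ is

$$
\operatorname{div}=\nu+3\ell z^2+\partial_zg. \tag{4}
$$

### 2.2 The return map

Let the type be elliptic and $\mu=\varepsilon^2$. On the plane $z=0$ write $w=e^{h+i\theta}$ and $\rho=e^h$. We take $\rho$, $\varepsilon/\rho$ and $\nu/\varepsilon$ small, and $o(\cdot)$ refers to the limit in which all three vanish.

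We call this part of the plane the *outer section* $\Sigma$, and we call the disc $\{z=0,\ |w|<\varepsilon\}$ the *neck*. The twist will be measured by

$$
L=\rho^{-p}\varepsilon^{p-1}\quad(p<1),\qquad L=\rho^{-1}\quad(p>1).
$$

In both cases $\varepsilon L=o(1)$.

**Proposition 2.1.** *The forward and backward $N$-orbits of $(h,\theta)\in\Sigma$ reach the neck at $x=\varepsilon^2\xi^\pm(h)$, where $(\xi^\pm)'\asymp-(\varepsilon/\rho)^p$. Wherever $\xi^-(P)=\xi^+(h)$ has a solution with $|P-h|\le1$, the return map of $N$ has the form*

$$
\mathcal N(h,\theta)=\big(P(h),\,\theta+T(h)\big),
$$

*with the following properties.*

1. *$P'\asymp1$ and $|T'|\le KL$. If $p<1$, then $T'\asymp-L$.*
2. *If $P(h)=h+O(\rho^2)$, then $1-P'(h)\asymp\rho$. If moreover $a>2/3$, the number $s=\nu\varepsilon^{-\gamma}\rho^{\gamma-2}$ is bounded.*
3. *If $a>2/3$ and $s$ is bounded, then $P$ is defined, $T''=O(L)$, and*

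$$
P(h)-h=\rho\,\big(c_1s+c_2\ell+o(1)\big),\qquad \varepsilon T=\frac{\pi}{\min(a,1)}+o(1), \tag{5}
$$

   *where $c_1,c_2>0$ depend only on $a$. The terms $o(1)$ remain so after differentiation in $(h,\log\varepsilon,s)$.*

**Proposition 2.2.** *In coordinates $O(\rho^4)$-close to $(h,\theta)$, the return map of $X_{\mu,\nu}$ is $\mathcal P=\mathcal N\circ S$. The difference $S-\mathrm{id}$ and its derivatives up to order three in $(h,\theta,\mu,\nu)$ are $O(\rho^4)$. There is a map $S_0$, determined by $X^*$, such that $S-S_0=O(\varepsilon\rho^4)$ in $C^2$.*

We call $S_0$ the *scattering map*. We write $F$ and $F_0$ for the $h$-components of $S$ and $S_0$. Let $F_0=\bar F(h)+f(h,\theta)$, where $f$ has zero mean in $\theta$.

### 2.3 The size of the scattering

**Theorem 2.3.** *Let $p<1$. Then $F_0$ is analytic, and $X^*$ is integrable if and only if $f\equiv0$. If $f\not\equiv0$, there are $A\in(0,\infty)$ and a set $\mathcal Z\subset\mathbb R$ of finite Lebesgue measure such that, as $h\to-\infty$:*

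1. *$f$ and its derivatives up to order two are bounded by $e^{-(A+o(1))/\rho}$;*
2. *$\max_\theta|\partial_\theta f|\ge e^{-(A+o(1))/\rho}$ for $h\notin\mathcal Z$.*

### 2.4 Torus or horseshoe

Call $h$ *balanced* if $P(h)=h+O(\rho^4)$. The next result shows that chaos can only occur near balanced loops.

**Proposition 2.4.** *Let $X^*$ be as in Theorem 1.1 and let $(\mu_j,\nu_j)\to0$. Let $\Lambda_j$ be the support of an ergodic measure of positive entropy for $X_{\mu_j,\nu_j}$, and suppose $\Lambda_j\to\{0\}$. Then the type is elliptic and, along a subsequence,*

$$
\mu=\varepsilon^2>0,\qquad \nu=o(\varepsilon),\qquad \varepsilon=o(\rho),
$$

*where $\rho=e^h=\max\{|w|:(w,0)\in\Lambda_j\}$. Moreover $h$ is balanced.*

We need two criteria for maps of an annulus.

**Lemma 2.5.** *Let $(h,\theta)\mapsto(h',\theta')$ embed $[h_-,h_+]\times\mathbb T$ into itself, and suppose that, for some $\kappa\in(0,1)$ and $\sigma,L>0$,*

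$$
|\partial_hh'|\le1-\kappa,\quad |\partial_\theta h'|\le\sigma,\quad |\partial_h\theta'|\le L,\quad |\partial_\theta\theta'-1|\le\kappa/4,\quad L\sigma\le\kappa^2/16 .
$$

*Then the maximal invariant set is an attracting Lipschitz graph over $\mathbb T$. In particular the entropy is zero.*

*Proof.* Put $m=\sqrt{\sigma/L}$ and consider pairs of points in the universal cover. If $|\Delta h|\le m|\Delta\theta|$, then

$$
|\Delta h'|\le(1-3\kappa/4)\,m|\Delta\theta|,\qquad |\Delta\theta'|\ge(1-\kappa/2)|\Delta\theta|,
$$

so the image pair satisfies the same inequality. For every other pair, $|\Delta h'|\le(1-3\kappa/4)|\Delta h|$.

A pair of the second kind in the invariant set would therefore have preimages with unbounded $\Delta h$. So the invariant set is a Lipschitz graph. It projects onto $\mathbb T$, because every iterate of the annulus does. Finally, circle homeomorphisms have zero entropy. ∎

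**Lemma 2.6.** *Let $p<1$ and $\mathcal B=[h_-,h_+]\times I$, where $I$ is an arc with $|I|\le\pi$. Suppose that $\mathcal P(\mathcal B)\subset[h_-,h_+]\times\mathbb T$ and that $|\partial_\theta F|\ge\sigma$ on $\mathcal B$. If $L\sigma|I|$ is large enough, then $\mathcal P$ has a horseshoe.*

*Proof.* Fix a large $K_1$ and consider graphs over $I$ in $\mathcal B$ with slope at most $K_1/L$. Write $(\tilde h,\tilde\theta)=S(h,\theta)$. Along such a graph, $|d\tilde h/d\theta|\ge\sigma/2$ and $d\theta'/d\tilde h=T'+O(1/\sigma)$. Hence the image under $\mathcal P$ has slope close to $P'/T'$ and winds at least $cL\sigma|I|$ times around the annulus.

The image thus contains two graphs of the same class. Their preimages are separated by a distance which is bounded below independently of the graph. Iterating gives $2^k$ separated orbit segments of length $k$, belonging to forward orbits which stay in $\mathcal B$. So the entropy is positive.

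By Katok's theorem [Kat80], a $C^2$ surface diffeomorphism with an ergodic measure of positive entropy has horseshoes in every neighborhood of its support. ∎

### 2.5 End of the proof of Theorems 1.1 and 1.2

Let $h_0$ be balanced. By Propositions 2.1 and 2.2, the annulus $\mathcal A=\{|h-h_0|\le\rho^2\}$ is mapped into its interior. Lemma 2.5 applies to it, with $\kappa\asymp\rho$, as soon as

$$
L\max_{\mathcal A}|\partial_\theta f|=o(\rho^2). \tag{6}
$$

Indeed, replacing $F_0$ by $F$ adds only $O(L\varepsilon\rho^4)$ to the left side. Condition (6) holds in three cases:

- if $p>1$, since then $L=\rho^{-1}$ and $\partial_\theta f=O(\rho^4)$;
- if $p<1$ and $X^*$ is integrable;
- if $p<1$ and $\rho\le(1-\eta')\rho_*$ with $\eta'>0$ fixed, by Theorem 2.3, since then $L\le\rho^{-1}e^{(1-\eta')A/\rho}$.

**Absence of chaos.** If the unfolding is chaotic, the variational principle gives sets $\Lambda_j$ as in Proposition 2.4. Each has a dense recurrent orbit and meets the interior of the trapping annulus $\mathcal A$. It therefore lies in the suspension of the maximal invariant set of $\mathcal A$, and (6) must fail. This proves the "only if" part of Theorem 1.1.

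Now let $p<1$ and put $J=c_2/c_1$. By (5), a balanced $h$ satisfies

$$
\nu=\big(J|\ell|+o(1)\big)\,\varepsilon^\gamma\rho^{2-\gamma}. \tag{7}
$$

So $\nu\le(1-\eta)\nu_*$ implies $\rho\le(1-\eta')\rho_*$. The same argument by contradiction gives the entropy statement in item 3(a).

Conversely, by (5) the equation $P(\bar F(h))=h$ defines a function $\nu(h)$ for each $\varepsilon$. It satisfies (7) and

$$
\frac{d\log\nu}{dh}=\frac{1-P'\bar F'}{\nu\,\partial_\nu P}\asymp1 . \tag{8}
$$

If $\nu/\mu$ is large and $\nu\le(1-\eta)\nu_*$, then $\nu=\nu(h)$ for some $h$, and Lemma 2.5 gives the torus of item 3(a).

**Horseshoes.** Let $f\not\equiv0$. By analyticity there are points $(h_0,\theta_0)$, with $e^{h_0}$ as small as we wish, at which $\partial_\theta f\ne0$. Fix one. For small $\varepsilon$, use (5) to choose $\nu_0$ such that

$$
P\big(F_0(h_0,\theta_0)\big)=h_0 . \tag{9}
$$

The map $h\mapsto P(F(h,\theta))$ is a contraction, uniformly in $\varepsilon$, and $\partial_\nu P=O(\varepsilon^{-\gamma})$. Choose a short interval around $h_0$, then a much shorter arc $I$ around $\theta_0$, then a small $c>0$, all independent of $\varepsilon$. For $|\nu-\nu_0|\le c\varepsilon^\gamma$ the hypotheses of Lemma 2.6 hold with $\sigma$ fixed, while $L\to\infty$. This proves item 1, and with it the "if" part of Theorem 1.1.

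For item 3(b), write $\nu=\nu(h_0)$. By (7), $(1+\eta')\rho_*\le\rho\le K\rho_*$. By (8), and because $\mathcal Z$ has finite measure, $h_0\notin\mathcal Z$ except for a proportion $o(1)$ of the values of $\nu$.

For such $h_0$ put $\sigma_0=e^{-A/\rho}$. Then $\sigma_0\ge\varepsilon^{(1-p)/(1+\eta')}$, so $S-S_0$ is negligible compared with $\sigma_0^{1+o(1)}$. By item 1 of Theorem 2.3, the annulus $|h-h_0|\le\sigma_0^{1/2}$ is mapped into itself. By both items, $|\partial_\theta F|\ge\sigma_0^{1+o(1)}$ on the part of it lying over some arc of length $\sigma_0^{o(1)}$. Since $L\sigma_0^{1+o(1)}\to\infty$, Lemma 2.6 applies.

The genericity statement is proved in Section 3.3, and item 2 in Section 6. ∎

## 3. The exponentially small behavior

### 3.1 Wave operators

Let $\Phi_N^t$ and $\Phi_X^t$ be the flows of $N$ and $X_{\mu,\nu}$, and put $W_t=\Phi_N^{-t}\circ\Phi_X^t$. In the complex case, $w$ and $\bar w$ are independent coordinates.

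**Lemma 3.1.** *Let $U$ be an open set of real or complex initial conditions, and let $\tau$ be large. Suppose that, for $Q\in U$ and $t$ in a real interval containing $0$, the function $d(t)=|\Phi_N^t(Q)|+|\mu|^{1/2}+|\nu|$ satisfies*

$$
d(t)\le K(\tau+|t|)^{-1/2},\qquad \Big|\int_0^td\,\Big|\le C\log(\tau+|t|).
$$

*Given $k$ and $m$, if $n$ is large enough then $W_t$ is defined at all points at distance at least $\tau^{-3}$ from $\partial U$, and*

$$
|\partial_tW_t|_{C^k}\le K(\tau+|t|)^{-m-1},\qquad |W_t-\mathrm{id}|_{C^k}\le K\tau^{-m}.
$$

*The derivatives are taken in $(Q,t,\mu,\nu)$.*

*Proof.* The matrix $DN$ is skew-Hermitian up to $O(d)$. By Gronwall's inequality, $D\Phi_N^t$ and its inverse are bounded by $(\tau+|t|)^C$. Variation of constants gives bounds of the same form for the higher derivatives, including those in the parameters.

Now $W_t$ solves

$$
\dot W=\big(D\Phi_N^t(W)\big)^{-1}R\big(\Phi_N^t(W)\big),\qquad W_0=\mathrm{id}.
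$$

The right side is $O((\tau+|t|)^{C-n/2})$ in $C^k(U)$, and the estimates follow by integration. ∎

When the interval is $\mathbb R$, the limits $W_{\pm\infty}$ exist and conjugate $X^*$ to $N$. Let $\Pi$ be the local projection onto $\Sigma$ along $N$. In Section 4.3 we check that

$$
S_0=\Pi\circ W_{+\infty}\circ W_{-\infty}^{-1}\big|_\Sigma , \tag{10}
$$

and that integrability is equivalent to $f\equiv0$.

### 3.2 Proof of Theorem 2.3

In this subsection $\mu=\nu=0$ and $\tau=1/\rho$.

**The homoclinic solution in complex time.** Let $(x_0,z_0)$ solve $\dot x=2axz$, $\dot z=z^2-x$ with initial value $(1,0)$. Put $y=x_0^{|1-1/a|}$. Conservation of $E$ gives, for $t>0$,

$$
z_0^2=\frac{y^{2/p}(1-y)}{|a-1|},\qquad t=\frac1{2\sqrt{|a-1|}}\int_y^1 v^{-1-1/p}(1-v)^{-1/2}\,dv .
$$

This is a Schwarz–Christoffel integral. It maps the lower half-plane conformally onto a polygon, spread over the plane. The polygon consists of a half-strip $\{\operatorname{Re}t>0,\ 0<\operatorname{Im}t\le t_0\}$ and the sector $\{0\le\arg(t-it_0)<\pi/p\}$. The point $y=\infty$ corresponds to $it_0$.

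By reflection, $(x_0,z_0)$ is holomorphic in $\operatorname{Re}t>0$ and continuous up to the boundary except at $\pm it_0$, and $\arg x_0$ is bounded. The expansions at $y=\infty$ and at $y=0$ give

$$
|z_0|+|x_0|^{1/2}\le\frac K{\operatorname{dist}(t,\pm it_0)},
$$

and, as $t\to\infty$,

$$
tz_0\to-\frac1{1-\xi_*},\qquad \frac{x_0}{z_0^2}\to\xi_*:=\max(0,1-a).
$$

The left half-plane is symmetric.

**Extension to almost a half-plane.** For a small $\alpha>0$, let $\mathcal D$ be the set of large $\tau$ with $\operatorname{Re}\tau>|\tau|^{1-\alpha}$. Consider the solution of (2) starting at $(\tau^{-2},0)$, for real $t\ge0$. Its quadratic approximation is $(\tau^{-2}x_0(t/\tau),\tau^{-1}z_0(t/\tau))$, and the path $t/\tau$ stays at distance at least $c|\tau|^{-\alpha}$ from $\pm it_0$.

Fix a large $t_1$. On $0\le t\le t_1|\tau|$, the integral of $|z|+|x|^{1/2}$ along the approximation is at most $C\alpha\log|\tau|+K$. In the scaled variables $(\tau\sqrt x,\tau z)$, the higher order terms are $O(|\tau|^{3\alpha-1})$. By Gronwall's inequality the scaled error is $O(|\tau|^{C\alpha-1})$. We fix $\alpha$ so small that this tends to zero.

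For $t\ge t_1|\tau|$ use $Y=-1/z$ and $\xi=x/z^2$. They satisfy

$$
\dot Y=1-\xi+O(1/Y),\qquad \dot\xi=-\frac{2\xi}{Y}\big(a-1+\xi+O(1/Y)\big).
$$

Initially $\xi-\xi_*$ and $\arg Y$ are small. As long as this persists, $|Y|\asymp t$ and

$$
\frac{d}{dt}|\xi-\xi_*|\le-\frac ct|\xi-\xi_*|+\frac K{t^2}.
$$

So it persists for all time, and $\int|\xi-\xi_*|\,dt/t$ is bounded. Hence, on this range, $\int z\,dt$ equals $-(1-\xi_*)^{-1}$ times the increment of $\log Y$, up to a bounded term. Its imaginary part is bounded. The same holds on the first range, because $\arg x_0$ is bounded.

Since $\Omega=1+\mathrm{const}\cdot z+O(|z|^2+|x|)$, the imaginary part of $\theta$ stays bounded. So $|w|,|\bar w|\le K|x|^{1/2}$. Negative times are treated in the same way.

Thus Lemma 3.1 applies, with $t\in\mathbb R$, on a complex flow box of unit length around the set $\{\tau\in\mathcal D,\ |\operatorname{Im}\theta|<2\}$. By (10), $F_0-h$ is holomorphic and bounded by $1$ for large $\tau$ with $\operatorname{Re}\tau>2|\tau|^{1-\alpha}$ and $|\operatorname{Im}\theta|<1$. Write

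$$
f=\sum_{j\ne0}f_j(\tau)e^{ij\theta}.
$$

**Upper bounds.** Let $|\arg\tau|\le c$. The estimates above also hold if the planar initial point is first moved along (2) for a complex time $t'$ with $|t'|\le c|\tau|$, while $\theta$ is kept near the real axis. Label such points by $(h,t',\theta)$.

The map $W_{+\infty}\circ W_{-\infty}^{-1}$ commutes with $N$. Its $h$-component therefore has Fourier coefficients

$$
f_j(\tau)\exp\Big(-ij\int_0^{t'}\Omega\,dt\Big).
$$

This holds for real $t'$, and then for complex $t'$ by analytic continuation. These coefficients are bounded by $1$. Taking $t'=\pm ic|\tau|$ gives

$$
|f_j(\tau)|\le e^{-c|j||\tau|}. \tag{11}
$$

**The exact rate.** We use the following form of the Ahlfors–Heins theorem [AH49].

> Let $G\not\equiv0$ be holomorphic in $\operatorname{Re}\zeta>0$, with $|G|\le1$. Then there is $B\in[0,\infty)$ such that $|G(\zeta)|\le e^{-B\operatorname{Re}\zeta}$ everywhere, and $\zeta^{-1}\log|G(\zeta)|\to-B$ as $\zeta\to+\infty$ along the reals, outside a set of finite logarithmic length.

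For large $\tau_1$, the map $\tau=\tau_1+\zeta+\zeta^{1-\alpha/2}$ sends the right half-plane into the domain of the $f_j$, because $\operatorname{Re}\zeta^{1-\alpha/2}\ge c|\zeta|^{1-\alpha/2}$. Both $\tau/\zeta$ and $d\tau/d\zeta$ tend to $1$ at infinity.

Each $f_j\not\equiv0$ therefore has a finite exponent $B_j$. By (11), $B_j\ge c|j|$, so $A=\min B_j$ exists and is positive. Use the exponents $B_j$ for finitely many $j$, and (11) for the rest. This gives $|f|\le e^{-(A+o(1))|\tau|}$ within distance $1$ of real $(\tau,\theta)$, and Cauchy's estimates give item 1.

Item 2 follows from $\max_\theta|\partial_\theta f|\ge|f_j|$, for a $j$ with $B_j=A$. Finite logarithmic length in $\tau$ means finite length in $h$. ∎

### 3.3 Non-integrability is open and dense

The normalization can be chosen to depend continuously on $X^*$, and the estimates of Lemma 3.1 are locally uniform. So $\partial_\theta F_0(h_0,\theta_0)$ is continuous in $X^*$. This proves openness.

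For density we use polynomial approximation, in the spirit of [BT86]. Let $X^*$ be integrable. In the original coordinates consider $X^*+\lambda|Q|^{2n}Y(Q)$, with $Y$ of class $C^4$. This perturbation changes only $R$. By the equation for $W_t$, the number

$$
\partial_\lambda\partial_\theta F_0(h_0,\theta_0)\big|_{\lambda=0}
$$

is a continuous linear functional of $Y\in C^4$.

A field $Y$ supported in a small flow box on the corresponding homoclinic orbit can change the 1-jet of $S_0$ at $(h_0,\theta_0)$ arbitrarily, to first order in $\lambda$. So the functional is not zero. By the Weierstrass theorem it is nonzero on some polynomial $Y$. For that $Y$ and all small $\lambda\ne0$, the singularity is not integrable. ∎

## 4. The return map. Proof of Propositions 2.1 and 2.2

### 4.1 Loops of the planar system

Put $q=\varepsilon^2+z^2$, $\xi=x/q$ and $d=(q+x)^{1/2}$. The *channel* is the region where $\xi$ is close to $\xi_*$.

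For later use we allow $|\nu|\le3\varepsilon$. Fix a large $M$ and let $z_1=M\varepsilon$. If $|\nu|\le\varepsilon/M$, we may also take $z_1=0$.

**Lemma 4.1.** *If $\rho$ and $\varepsilon/\rho$ are small, the forward and backward orbits of $(\rho^2,0)$ enter the channel and follow it from $z=\mp c\rho$ to $z=\mp z_1$. For $\varepsilon=0$ they tend to the origin. Along both half-loops,*

$$
d\asymp\frac1{\rho^{-1}+|t|},\qquad x^{-1/a}d^2\asymp\begin{cases}\rho^{2-2/a},&a>1,\\ d^{-p},&a<1.\end{cases} \tag{12}
$$

*In the channel, $\dot z\asymp q$ and, at fixed $z$, $\partial_h\xi\asymp-(q/\rho^2)^{p/2}$. If $\nu=o(\varepsilon)$, then $\xi=\xi_*+o(1)$ wherever $q=o(\rho^2)$.*

*Proof.* After scaling by $\rho$, system (2) is a small perturbation of the one solved by $(x_0,z_0)$. So in a time $O(1/\rho)$ the orbit reaches $z=\mp c\rho$, with $\xi-\xi_*$ small and positive and $\partial_h\xi\asymp-1$. From there on,

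$$
\dot z=q(1-\xi+e),\qquad \frac{d\xi}{d\log q}=\frac{\xi\,(a-1+\xi-e)}{1-\xi+e}, \tag{13}
$$

where $e=(\nu z+\ell z^3+g)/q$. We have $|e|+|\partial_\xi e|\le|\nu|q^{-1/2}+Kq^{1/2}$. This bound and its integral in $\log q$ are $O(1/M+\rho)$, and they are $o(1)$ if $\nu=o(\varepsilon)$.

For $e=0$, the right side of the second equation vanishes at $\xi_*$ with derivative $p/2>0$. So $\xi_*$ attracts as $q$ decreases. By variation of constants, $\xi$ stays near $\xi_*$, the integral $\int|\xi-\xi_*|\,d\log q$ is bounded, and the last claim holds.

The coefficient of the variational equation is $p/2+O(|\xi-\xi_*|+|e|+|\partial_\xi e|)$. This gives the estimate of $\partial_h\xi$. For $a>1$ the same argument applied to $\log\xi$ gives $\xi\asymp(q/\rho^2)^{p/2}$. For $a<1$ we have $\xi\asymp1$. Together with $dt\asymp dz/q$, this gives (12). ∎

### 4.2 Proof of Proposition 2.1

Take $z_1=0$. The claims about $\xi^\pm$, and $P'\asymp1$, follow from Lemma 4.1.

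**The twist.** Let $\Theta^\pm(h)$ be the angles swept along the two half-loops, so that $T(h)=\Theta^+(h)+\Theta^-(P(h))$. The part outside the channel contributes $O(1/\rho)$ to $\Theta^\pm$ and to its derivative. In the channel,

$$
\frac{d\theta}{dz}=\frac{\Omega}{q(1-\xi+e)},
$$

and the derivative of the right side in $\xi$ is $\asymp1/q$. So the channel contributes to $(\Theta^\pm)'$ an amount

$$
\asymp-\rho^{-p}\int_0^{c\rho}(\varepsilon^2+z^2)^{p/2-1}\,dz\asymp-L .
$$

For $p<1$ this dominates $1/\rho$. This proves item 1.

**The energy balance.** Let $E_0(h)$ be the energy at $(\rho^2,0)$. Then $E_0'=(2/a+o(1))\rho^{2-2/a}$. By (3), the energies at the neck are

$$
E^\pm(h)=E_0(h)\pm2\int x^{-1/a}\big(\nu z^2+\ell z^4+O(d^5)\big)\,|dt|, \tag{14}
$$

where each integral is over the corresponding half-loop. Since $\partial_xE=a^{-1}x^{-1-1/a}(x-q)$ is negative in the channel, $P$ is determined by $E^-(P)=E^+(h)$.

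*The case $a>2/3$.* By (12),

$$
\int x^{-1/a}z^2\,|dt|\asymp\varepsilon^{-\gamma}\rho^{\gamma+1-2/a},\qquad \int x^{-1/a}d^4\,|dt|\asymp\rho^{3-2/a}.
$$

So $P(h)=h+O(\rho^2)$ forces $s$ to be bounded. Conversely, if $s$ is bounded then $E=E_0(1+O(\rho))$ along both half-loops.

In the first integral substitute $z=\varepsilon\zeta$. For bounded $\zeta$ we have $x^{-1/a}\sim E_0/q$ if $a>1$, and $x\sim(1-a)q$ if $a<1$. In the integral of $x^{-1/a}z^4$, scale by $\rho$; the orbit then converges to $(x_0,z_0)$. In both cases (12) provides an integrable majorant. Therefore

$$
E^\pm(h)=E_0(h)\pm\rho^{3-2/a}\big(k_1s+k_2\ell+o(1)\big), \tag{15}
$$

with $k_1,k_2>0$ depending only on $a$. This gives the first formula in (5). The substitution $z=\varepsilon\zeta$ also gives $\varepsilon\Theta^\pm\to\pi/(2(1-\xi_*))$, which is the second.

These computations remain valid for $(h,\log\varepsilon,s)$ in a complex polydisc of fixed radius around real values. Indeed, outside the channel the problem is a regular perturbation. In the channel we integrate along $z=\varepsilon\zeta$ with $\zeta$ real, so that $d\log q$ in (13) is still real. Cauchy's estimates now give the claims on derivatives, including $T''=O(L)$. This proves item 3.

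At fixed $\varepsilon$ and $\nu$ we have $\partial_hs=(\gamma-2)s$. Where $c_1s+c_2\ell=o(1)$, formula (5) therefore gives

$$
P'-1=\big((2-\gamma)c_2\ell+o(1)\big)\rho .
$$

This is item 2 for $a>2/3$.

*The case $a<2/3$.* Now $p>1$, and the two integrals above are $\asymp\varepsilon^{-1-p}$ and $\asymp\varepsilon^{1-p}$. So $P(h)=h+O(\rho^2)$ implies $\nu=O(\varepsilon^2)$.

The flux density through $\Sigma$ has bounded logarithmic derivative in $h$, and the loop takes a time $O(1/\varepsilon)$. By Liouville's formula and (4),

$$
\log P'=\int\operatorname{div}\,dt+O(\rho^2)=3\ell\int z^2\,dt+O(\varepsilon+\rho^2)\asymp-\rho .\qquad∎
$$

### 4.3 Proof of Proposition 2.2

By (12), Lemma 3.1 applies with $\tau=1/\rho$ on a $c\rho$-neighborhood of the circle $\{z=0,\ |w|=\rho\}$. The times at which these $N$-orbits reach $z=\mp z_1$ are of order $1/\varepsilon$, and differ from one another by $O(L)=o(1/\varepsilon)$. We may therefore use a common time interval which goes slightly beyond all of them.

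Since $\Phi_X^t=\Phi_N^t\circ W_t$, the $X$-orbit of $Q\in\Sigma$ also reaches $z=\mp z_1$, at a time $t^\pm(Q)$. It arrives at the same point as the $N$-orbit of

$$
W^\pm(Q):=\Pi\big(W_{t^\pm(Q)}(Q)\big).
$$

At the crossing $\dot z\asymp\varepsilon^2$, so the derivatives of $t^\pm$ are $O(\varepsilon^{-C})$. At that time the $t$-derivatives of $W_t$ are $O(\varepsilon^m)$. The projection $\Pi$ and the coordinates $(h,\theta)$ cost only a factor $\rho^{-C}$. Taking $m$ large, we get $W^\pm=\mathrm{id}+O(\rho^4)$ in $C^3$, parameters included.

Let $z_1=0$. A point $Q$ returns to $Q'$ exactly when $W^-(Q')=\mathcal N(W^+(Q))$. So $W^-$ conjugates the return map to $\mathcal N\circ S$, with $S=W^+\circ(W^-)^{-1}$.

As the parameters tend to zero, continuous dependence on bounded time intervals and the uniform tail bound of Lemma 3.1 show that $S$ tends to the map (10). Integrating the parameter derivatives along $(\lambda^2\mu,\lambda\nu)$, $0<\lambda\le1$, gives $S-S_0=O(\varepsilon\rho^4)$ in $C^2$. ∎

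Finally let $p<1$ and $\mu=\nu=0$. By (14) and (15), the energy along $N$-orbits has limits $E^\pm(h)$, and these have nonzero derivative. The $X^*$-orbit of $Q$ differs from the $N$-orbit of $W_{\pm\infty}(Q)$ by $O(|t|^{C-m})$. Hence $H^\pm$ exist and equal $E^\pm\circ W^\pm$ on $\Sigma$. They are everywhere dependent exactly when $\partial_\theta F_0\equiv0$.

## 5. Location of the invariant sets. Proof of Proposition 2.4

We drop the index $j$ and pass to subsequences freely. A dense subset of $\Lambda$ has orbits which are dense in both time directions.

### 5.1 The quadratic limit

Let $\delta=|\mu|^{1/2}+|\nu|$, and let $D$ be the larger of $\delta$ and $\max_\Lambda|(w,z)|$. Scale space by $D$ and time by $1/D$. Up to $o(1)$, the functions $(x,z)$ then satisfy

$$
\dot x=2axz,\qquad \dot z=\bar\mu+\bar\nu z+z^2+bx, \tag{16}
$$

where $\bar\mu=\lim\mu/D^2$ and $\bar\nu=\lim\nu/D$. The projections of the sets $\Lambda$ converge to a compact invariant set $\bar\Lambda\subset\{x\ge0\}$, on which (16) is chain transitive.

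**Lemma 5.1.** *The type is elliptic, $\bar\nu=0$ and $\bar\mu\ge0$.*

*Proof.* Suppose the conclusion fails. We first show that (16) has no closed orbit and no cycle of connections. Such a cycle $\Gamma$ cannot lie in the axis $x=0$, so it visits both half-planes $\pm az>0$.

Let $ab>0$. On $z=0$ we have $a\dot z=ab(x-x_c)$, with $x_c=-b\bar\mu$. So each arc of $\Gamma$ in $\{az>0\}$ starts at $x\ge x_c$ and ends at $x\le x_c$. But $x$ is nondecreasing on these arcs, and increases on at least one of them. This is a contradiction.

Let the type be elliptic. If $\Gamma\subset\{x>0\}$, the identity $\dot E=2\bar\nu x^{-1/a}z^2$ forces $\bar\nu=0$, and passing upwards through $z=0$ forces $\bar\mu>0$. If $\Gamma$ meets the axis, it arrives at an equilibrium with $z\le0$ and leaves from one with $z\ge0$. Bounded orbits in the axis move downwards, so both equilibria are the origin and $\bar\mu=0$. Arriving from $z<0$ requires $\bar\nu\le0$, and leaving into $z>0$ requires $\bar\nu\ge0$. Both alternatives are excluded by our supposition.

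By the Poincaré–Bendixson theorem, the equilibria now form a Morse decomposition of $\bar\Lambda$. So $\bar\Lambda$ is a single equilibrium. By the choice of $D$, this implies $(\bar\mu,\bar\nu)\ne0$.

If the equilibrium is off the axis, it is hyperbolic. Use $\theta=\arg w$ as time. The difference of two solutions in $\Lambda$ is a bounded solution of a linear system which, in slow time, is close to a hyperbolic one. It therefore vanishes, and $\Lambda$ is a periodic orbit.

Suppose the equilibrium is $(0,z_*)$. The difference of two orbits in $\Lambda$ then solves a linear system which, up to a rotation of $w$ and $o(1)$, has rate $az_*$ in $w$ and rate $\bar\nu+2z_*$ in $z$. These rates are not both zero. If neither is, $\Lambda$ is a point.

If one rate is zero, consider the cone where the other component dominates. It is invariant and expanded in one direction of time, so a bounded difference cannot lie in it. Hence $\Lambda$ is a Lipschitz graph over the $w$-plane or the $z$-axis. Its flow is then conjugate to part of a planar flow, which has zero entropy.

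Each case contradicts the positivity of the entropy. ∎

### 5.2 Ovals of size $\varepsilon$

We now exclude $\bar\mu>0$. In that case $\mu=\varepsilon^2$ and $\nu=o(\varepsilon)$, and we scale by $\varepsilon$. Then $\bar\Lambda$ is a union of ovals of $E$ around the center $(1,0)$, possibly including the center.

For a function $k$, let $\mathcal M(k)$ be its time average along an oval minus its average over the interior, the latter taken with the area form of (4). The next lemma is the inequality behind the known uniqueness of the planar limit cycle [Zol84, CLW89]. We include a short proof, using the device of [LZ96].

**Lemma 5.2.** *$\mathcal M(z^2)>0$ on every oval.*

*Proof.* Put $u=x^{-1/(2a)}$ and $v=-uz$. Then $E=v^2+V(u)$ with $V=u^2+u^{2-2a}/(a-1)$, and the area form is a multiple of $du\,dv$. Let $u_-(e)<1<u_+(e)$ solve $V=e$. The integrals of $1$ and of $z^2$ over the interior of an oval are

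$$
I_0=2\int^E\sqrt{E-e}\,(u_+'-u_-')\,de,\qquad I_1=\int^E\sqrt{E-e}\,\big(u_-^{-1}-u_+^{-1}\big)\,de .
$$

We have $\mathcal M(z^2)=I_1'/I_0'-I_1/I_0$. Differentiation multiplies the kernel by $1/(2(E-e))$, which increases with $e$. So it suffices to show that $\chi=(u_-^{-1}-u_+^{-1})/(u_+'-u_-')$ is strictly increasing.

Write $u_\pm^2=G\exp(\pm y)$ and $k=a-1$. Then $G^a=\sinh(ky)/(k\sinh y)$. Let $\beta=d\log G/dy=(k\coth ky-\coth y)/a$. Direct computation gives

$$
a(1-\beta)\sinh y=\exp(y)\,(1-u_+^{-2a}),\qquad a(1+\beta)\sinh y=\exp(-y)\,(u_-^{-2a}-1),
$$

$$
\chi=\frac{2a(1-\beta^2)\sinh y}{\beta+\coth(y/2)} .
$$

In particular $|\beta|<1$. Also $a\beta'=\sinh^{-2}y-k^2\sinh^{-2}ky$ has the sign of $a-2$.

If $a\ge2$, both $(1-\beta)\sinh y$ and $(1+\beta)/(\beta+\coth(y/2))$ increase. If $a<2$, then $1-\beta$ increases, while

$$
\frac{\beta+\coth(y/2)}{(1+\beta)\sinh y}=\frac1{\sinh y}+\frac{2a}{(1-\exp(-y))(u_-^{-2a}-1)}
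$$

decreases. ∎

With $\theta$ as time, the scaled system is $\varepsilon$ times an autonomous planar field, plus a periodic term $O(\varepsilon^{n-1})$. By the implicit function theorem it has a periodic solution near the center. We move this solution to the equilibrium of the autonomous part.

A further periodic polynomial change makes the 8-jet at that point independent of $\theta$. It is found by contraction, since the field is $O(\varepsilon)$ and $\partial_\theta$ is invertible on functions of zero mean. Both changes are $O(\varepsilon^{n-2})$-close to the identity.

Include the correction of the jet in the autonomous part. In the scaled time, this part has divergence

$$
\nu/\varepsilon+3\varepsilon\ell z^2+\varepsilon^2k(x,z),
$$

with $k$ bounded in $C^2$. The remainder is $O(\varepsilon^{n-3})$ and vanishes to order nine at the equilibrium.

Take as section the half-line from the equilibrium in the direction of increasing $x$. In this subsection only, let $e^h$ be the distance to the equilibrium, and put $\kappa=\varepsilon e^{2h}$. By Gronwall's inequality in logarithmic polar coordinates, the return map is

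$$
(h,\theta)\mapsto\big(P(h),\theta+T(h)\big)+O(\kappa^4)\quad\text{in }C^1,
$$

with $P'\asymp1$ and $|T'|\le K/\varepsilon$.

We claim that $P(h)=h+O(\kappa^2)$ implies $1-P'\asymp\kappa$. Close the planar orbit by a segment of the section. By Green's formula, the area average of the divergence is $O(\kappa^2)$. If $t_*\asymp1$ is the return time, Liouville's formula then gives

$$
\log P'=t_*\big(3\varepsilon\ell\,\mathcal M(z^2)+\varepsilon^2\mathcal M(k)\big)+O(\kappa^2).
$$

If $e^h$ stays away from zero, the claim follows from Lemma 5.2. If $e^h\to0$, the orbit is within $O(e^{2h})$ of a linear rotation on an ellipse centered at the equilibrium. Then $\mathcal M(k)=O(e^{2h})$ and $\mathcal M(z^2)\asymp e^{2h}$, and the claim follows again.

The set $\Lambda$ is not the central periodic orbit, so it meets the section. Let $h_0$ be the largest value of $h$ there. The image and the preimage of the corresponding point have $h\le h_0$, so $P(h_0)=h_0+O(\kappa^4)$. By the claim, the annulus $|h-h_0|\le\kappa^2$ is mapped into its interior and satisfies the hypotheses of Lemma 2.5. So $\Lambda$ has zero entropy, a contradiction.

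### 5.3 Large loops

We are left with $\bar\mu=\bar\nu=0$. Then $\bar\Lambda$ contains a nonconstant bounded orbit, which is a scaled copy of $(x_0,z_0)$. Hence $\delta=o(\rho)$, and $\Lambda$ meets both $\{z>c\rho\}$ and $\{z<-c\rho\}$.

A dense orbit must therefore cross the plane $z=-\nu/2$ upwards. On that plane,

$$
\dot z=\mu-\nu^2/4-x+O(\delta^3+x^2).
$$

If $\delta=0$, the crossing point would be the equilibrium, which is impossible. So $\delta>0$, and the formula gives $\mu=\varepsilon^2>0$ and $|\nu|\le3\varepsilon$. Lemma 4.1 and the construction of $W^\pm$ are thus available with $z_1=M\varepsilon$.

**A barrier.** The backward orbits of the circle $\{z=0,\ |w|=\rho\}$ form a tube. It ends on a closed curve $\mathcal C$ around the axis, in the plane $z=z_1$. We claim that *no point of $\Lambda$ lies inside $\mathcal C$*.

The tube and the two discs bounded by its ends enclose a solid. An orbit starting inside $\mathcal C$ leaves this solid. It cannot re-enter through the tube, nor through the upper disc, where $\dot z>0$. So when it next reaches $z=0$, it has $|w|>\rho$. Applied to a dense orbit, this contradicts the definition of $\rho$.

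**Proof that $\nu=o(\varepsilon)$.** Suppose that $|\nu|\ge c\varepsilon$. This step does not use the sign of $\ell$, so by reversing time we may assume $\nu>0$. Put $\mathcal E=\rho^{2-2/a}$ if $a>1$, and $\mathcal E=\varepsilon^{-p}$ if $a<1$.

Apply (14) to the half-loops ending at $z=\mp M\varepsilon$. By (12), the term in $\nu$ is at least $c\mathcal E$, and the other terms are $O(\rho\mathcal E)$. Replacing $h$ by $h+O(\rho^4)$ changes $E_0$ by $o(\mathcal E)$. So, for some $c'>0$:

- orbits starting on or very near the circle reach $z=-M\varepsilon$ with $E>E_0+2c'\mathcal E$;
- $E<E_0$ on $\mathcal C$.

Consider the region

$$
\mathcal R=\{|z|\le M\varepsilon,\ x<q,\ E\ge E_0+c'\mathcal E\},
$$

with the axis included. There $\xi\le\xi_*+o(1)$. Consequently $\dot z\ge c\varepsilon^2$ in $\mathcal R$, both at $z=-M\varepsilon$ and for $z\ge-c\varepsilon$.

In the part of $\mathcal R$ where $E\le E_0+2c'\mathcal E$, we have $x^{-1/a}\varepsilon^2\asymp\mathcal E$. So $x\ge\varepsilon^C$ there, and the full system satisfies

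$$
\dot E=2x^{-1/a}\big(\nu z^2+O(\varepsilon^4)\big).
$$

This is negative only if $|z|\le K\varepsilon^{3/2}$. That slab is crossed once, in a time $O(\varepsilon^{-1/2})$, with a loss of energy $O(\varepsilon^{3/2}\mathcal E)$.

Hence a dense orbit passing very near the circle enters $\mathcal R$ and stays there until it reaches $z=M\varepsilon$. It then lies inside $\mathcal C$, a contradiction.

**Proof that $h$ is balanced.** We may now take $z_1=0$. The forward orbit of a point of $\Lambda$ on the circle does not arrive inside $\mathcal C$. Since $\xi^\pm$ are decreasing and $W^\pm=\mathrm{id}+O(\rho^4)$,

$$
\xi^+(h-K\rho^4)\ge\xi^-(h+K\rho^4).
$$

Reversing time gives the same inequality with $\xi^+$ and $\xi^-$ exchanged. Their derivatives are comparable, so $P(h)=h+O(\rho^4)$. ∎

## 6. Homoclinic tangencies. Proof of item 2 of Theorem 1.2

By Weierstrass preparation, for $h_0$ outside a discrete set, $\partial_\theta f$ has the following form near each of its zeros on $\{h=h_0\}$: it is $(\theta-\vartheta(h))^j$ times a nonvanishing analytic function. Fix such an $h_0$, with $\rho=e^{h_0}$ small. Let $\theta_c=\vartheta(h_0)$ be a maximum point of $f(h_0,\cdot)$, so that $j$ is odd there.

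Choose $\theta_0$ with $\partial_\theta f(h_0,\theta_0)\ne0$, and a short arc $I$ around it. By Theorem 2.3 we may do this with $h_0\notin\mathcal Z$, so that $\partial_\theta f\neq0$ over $I$ throughout the annulus

$$
\mathcal A'=\{|h-h_0|\le e^{-A/(2\rho)}\}.
$$

For a small $\varepsilon_0$ choose $\nu$ by (9). Keep $\nu$ fixed and put $\varepsilon=\varepsilon_0+\lambda\varepsilon_0^2$, with $\lambda$ in a large fixed interval. As in Section 2.5, $\mathcal A'$ is mapped into its interior. From now on $\varepsilon_0\to0$, and constants may depend on $h_0$, except in terms $O(\rho^k)$.

By Propositions 2.1 and 2.2, $\partial_\lambda P$ and $\partial_\lambda S$ are $O(\varepsilon)=o(1/L)$, and $\partial_\lambda T\asymp-1$. The function $v=-\partial_\lambda T/T'$ has modulus $\asymp1/L$. Its logarithmic derivative in $h$ is bounded independently of $\rho$, so it is constant on $\mathcal A'$ up to a factor $1+O(\rho^2)$.

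**The saddle.** For $\theta\in I$, let $h(\theta)$ be the fixed point of the contraction $P(F(\cdot,\theta))$. The angle gained by $(h(\theta),\theta)$ in one return has derivative of modulus $\asymp L$ in $\theta$. So $\mathcal P$ has a fixed point $O$ within $O(1/L)$ of $(h_0,\theta_0)$. Its trace has modulus $\asymp L$, and its determinant is $P'\det DS\in(0,1)$. Thus $O$ is a dissipative saddle.

**Its invariant manifolds.** Write $(\tilde h,\tilde\theta)=S(h,\theta)$. Consider graphs $h=U(\theta,\lambda)$ and $\tilde h=V(\tilde\theta,\lambda)$ whose first two angular derivatives and first $\lambda$-derivative are $O(1/L)$. Call them *u-curves* and *s-curves* respectively.

The map $S$ sends a u-curve over $I$ to a graph $\tilde\theta=\Gamma(\tilde h,\lambda)$, bounded in $C^2$, with $\partial_\lambda\Gamma=O(1/L)$. Solve $\theta'=\Gamma+T$ for $\tilde h$. This shows that the image under $\mathcal P$ consists of u-curves with

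$$
U'=(1+o(1))\,P'/T',\qquad \partial_\lambda U=(1+o(1))\,P'v. \tag{17}
$$

In the same way, $S^{-1}$ sends a piece of an s-curve lying over $I$ to a graph $\theta=\Gamma(h,\lambda)$. Its preimage under $\mathcal N$ is $\tilde\theta=\Gamma(P(\tilde h),\lambda)-T(\tilde h)$. This consists of s-curves with

$$
V'=-(1+o(1))/T',\qquad \partial_\lambda V=(1+o(1))\,v. \tag{18}
$$

By the graph transform, the local invariant manifolds of $O$ are of these two kinds. In particular, $W^u(O)$ contains a u-curve $U$ around the whole circle, at height $h_0+O(1/L)$.

Moreover, every point of $S(\mathcal A')$ near the image of $U$ is within $K/L$ of an s-curve contained in $S(W^s(O))$. To see this, take a segment of length $K/L$ through the point, in the $\tilde h$-direction. Its image under $\mathcal N$ contains a u-curve over $I$. If a u-curve over $I$ has height $h$, the image of its part $|\theta-\theta_0|\le K/L$ contains another one, at height $P(F(h,\theta_0))+O(1/L)$. By contraction, finitely many steps lead to a u-curve at height $h_0+O(1/L)$, and this curve crosses the local stable manifold. Pulling that manifold back along the resulting orbit gives the required s-curve.

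**The tangency.** For such an s-curve $V$, and $\theta$ near $\theta_c$, put

$$
\Delta(\theta,\lambda)=F(U,\theta)-V\big(\tilde\theta(U,\theta)\big).
$$

By (17), (18) and $S-S_0=o(1/L)$,

$$
\partial_\theta\Delta=\partial_\theta f(U,\theta)+\frac{2+O(\rho)}{T'},\qquad \partial_\theta^2\Delta=\partial_\theta^2f(U,\theta)+O(1/L).
$$

Since $j$ is odd, $\partial_\theta\Delta$ has a zero near $\theta_c$. At any such zero, $|\theta-\vartheta(U)|\asymp L^{-1/j}$, and therefore $\partial_\theta^2\Delta\asymp-L^{-1+1/j}$. So the critical point is unique and nondegenerate.

Let $\Delta_*(\lambda)$ be the critical value. We can choose $V$ so that $|\Delta_*(0)|\le K/L$. By (17), (18) and $1-P'\asymp\rho$,

$$
\Delta_*'(\lambda)=v\,\big(P'-1+O(\rho^2)\big),\qquad\text{hence}\qquad|\Delta_*'|\ge c/L .
$$

These constants do not depend on the interval of $\lambda$. If that interval is large enough, $\Delta_*$ has a simple zero in it. This is a quadratic homoclinic tangency of $O$, and it unfolds generically.

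To conclude, we use two known results on smooth one-parameter families of surface diffeomorphisms which generically unfold a quadratic homoclinic tangency of a dissipative saddle. Such a family has Hénon-like strange attractors for a set of parameters of positive measure [MV93]; the rescaling needed for this holds without linearization hypotheses [GST08]. It also has parameters with infinitely many sinks [PT93]. ∎
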